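# Nearly log² n Probes per Bit: Cell-Probe Bounds for Online Pattern Matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditional lower bounds for pattern matching in a stream. Previous bounds for explicit online and dynamic problems force at most $O(\log n)$ probes for each bit of input and output, even when a memory cell holds a single bit. We raise this limit almost quadratically.

- For online dictionary matching with wildcards, where one bit arrives and one bit is output at each step, we prove a lower bound of $\Omega(\log^2 n/(\log\log n)^3)$ bit probes per step. It is amortised, allows bounded error and unlimited preprocessing, and is tight up to $\log\log n$ factors for the dictionaries we use.
- The same bound holds for regular expression matching, and for the edit or Hamming distance between the latest symbols of the stream and the closest substring of a fixed string. It also gives a fixed linear context-free language whose online recognition needs $n\log^{2-o(1)}n$ bit probes.
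- With logarithmic word size, online edit distance with metric costs needs $\Omega((\log n/\log\log n)^2)$ probes per symbol, even if all costs are within a factor of two of each other. For unit costs, $O(\log n)$ probes are known to suffice.

## 1 Introduction

In an online pattern matching problem, a fixed object of size $n$ is given in advance and $\delta$-bit symbols then arrive one by one. An output is required after every arrival. We ask how many memory cells of $w$ bits an algorithm must access per arrival.

Clifford, Jalsenius and Sach [4] studied this question for small symbols and small cells. For $w=1$ and a constant alphabet, they proved lower bounds of $\Omega(\log n/\log\log n)$ for Hamming distance and convolution, and $\Omega(\sqrt{\log n}/(\log\log n)^{3/2})$ for edit distance.

These bounds lie under a ceiling shared by the known methods. There are $\log n$ time scales, and each scale is charged a number of probes bounded by the length of an input or an output. The bounds of order $(\log n/\log\log n)^2$ for dynamic data structures [9, 12, 17] also respect this ceiling, because their operations have $\Omega(\log n)$ bits. We know of no earlier amortised bound of $\omega(\log n)$ probes per input and output bit for an explicit problem, at any cell size. Our main result is such a bound.

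Throughout, $1\le w\le(\log n)^{O(1)}$. All lower bounds apply to randomised algorithms that get each output right with probability at least $2/3$.

**Dictionary matching.** A *pattern* is a string of symbols and wildcards. The wildcard `?` matches any one symbol.

**Problem 1 (Online dictionary matching with wildcards).** A set $\mathcal D$ of patterns of total length at most $n$ is fixed. After each arrival, output 1 if some pattern matches a suffix of the stream, and 0 otherwise.

Call $\mathcal D$ *sparse* if all its patterns have the form $y\,?^{e}\,x$, where all strings $x,y$ are wildcard-free and have one common length of $O(\log n)$ bits, and each $x$ occurs with at most $\log n$ values of $e$. Sparse dictionaries have a simple algorithm: store the stream, read the current $x$, and read the string $y$ for each relevant $e$. For $w\le\log n$ this takes $O(\log^2 n/w)$ probes. We show that it is nearly optimal.

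**Theorem 1.** *For binary streams and sparse dictionaries, the expected amortised time per output for Problem 1 is*
$$\Omega\left(\frac{\log^2 n}{(w+\log\log n)(\log\log n)^2}\right).$$
*In particular, $\Omega(\log^2 n/(\log\log n)^3)$ bit probes are needed per bit. This holds for uniformly random streams.*

**Theorem 2.** *For alphabets of size at most $n$, the expected amortised time per output for Problem 1 is*

1. *$\Omega(\log^2 n/(w+\log\log n))$ for sparse dictionaries;*
2. *$\Omega((\log n/\log\log n)^2)$ for general dictionaries.*

Part 1 is tight for $\log\log n\le w\le\log n$. At $w=1$ it gives $\Omega(\log^2 n/\log\log n)$. The highest previous bit-probe bound we know for an explicit dynamic decision problem is $\Omega((\log n/\log\log n)^2)$ [17]. Part 2 is a streaming counterpart of a theorem of Ko [11], and we need it for Theorem 4.

**Edit distance and other problems.** The edit distance problem of [4] compares a fixed string $F$ with the best suffix of the stream. We consider two variants. The first minimises over parts of $F$ instead, and the second adds costs.

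**Problem 2 (Online closest substring).** A string $F$ of length $n$ and a window length $\ell$ are fixed. After each arrival, from the $\ell$-th onwards, output the minimum distance between the latest $\ell$ symbols and a substring of $F$.

**Theorem 3.** *The bound of Theorem 1 holds for each of the following.*

1. *Problem 2 over three symbols, under either unit-cost edit distance or Hamming distance.*
2. *Online membership for a regular expression of size $n$ over a binary alphabet.*

*Moreover, there is a linear context-free language for which deciding membership of every prefix of an $n$-symbol input, online, needs $\Omega(n\log^2 n/(\log\log n)^3)$ bit probes.*

**Problem 3 (Online weighted edit distance).** A string $F$ of length $n$ is fixed, together with costs for insertions, deletions and substitutions. After each arrival, output the minimum cost of editing $F$ into a suffix of the stream.

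**Theorem 4.** *For alphabets of polynomial size, the expected amortised time per output for Problem 3 is $\Omega((\log n/\log\log n)^2)$. This holds for symmetric integer costs in a range $[C,2C]$ with $C=n^{O(1)}$. Such costs form a metric.*

For $w=\Theta(\log n)$, the algorithm of [4] solves the unit-cost problem with $O(\log n)$ probes per symbol. Theorem 4 therefore separates weighted from unweighted online edit distance unconditionally.

Two questions remain open. We do not improve the bound of [4] for its own unit-cost edit distance problem, and none of our bounds exceeds $\log^2 n$ probes per operation.

### 1.1 Prior work

Bounds of the form $\Omega(\delta\log n/w)$ for online convolution and Hamming distance [2, 3] use the information transfer method of Pătraşcu and Demaine [16]. The method was adapted to small cells in [4]. A version with intervals of unequal length [5] gives $\Omega(\log^2 n/(w\log\log n))$ for a problem on bit streams, with $w=\Omega(\log n)$. It depends on each output carrying $\Omega(\log n)$ bits.

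Larsen [12] combined the chronogram method [6] with cell sampling [15] to obtain $\Omega((\log n/\log\log n)^2)$ for dynamic problems with long outputs. For one-bit outputs, Larsen, Weinstein and Yu [13] reached $\log^{3/2-o(1)}n$. Ko reached $\Omega((\log n/\log\log n)^2)$ [9, 10], and later allowed amortisation and error [11]. Queries have $\Omega(\log n)$ bits in all these results.

The closest result to Theorem 1 is Ko's bound for streaming regular expression membership [10]. Over a binary alphabet it is $\Omega(\log n/(\log\log n)^2)$ probes per bit in the worst case, with $w=\Theta(\log n)$. Theorem 3 gives this bound in amortised form, and shows that it grows by almost a factor of $\log n$ as the cells shrink to single bits.

Kim and Park [8] applied [9] to linear context-free languages. Our language is a variant of the one Gallaire used for Turing machines [7]. Conditional bounds for dictionaries with one gap per pattern appear in [1].

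### 1.2 The cell-probe model

Memory is an unbounded array of $w$-bit cells. Each read or write is one probe, and computation is free. The case $w=1$ is the *bit-probe model*.

The algorithm may depend arbitrarily on the fixed input. It knows the index of the current arrival and has free access to a random string. It may also keep a free *register* of $n^{o(1)}$ bits between arrivals. Its initial memory and register may depend on the fixed input and on the random string.

The expected amortised time is at most $t$ if every stream of $M$ symbols costs at most $tM$ probes in expectation. Our bounds hold even if this is required only of streams of length $\Theta(n)$.

### 1.3 Technical contributions

Consider two adjacent time intervals. If the second has $k$ one-bit outputs, an entropy argument can force it to read only about $k$ bits written in the first. We force almost $k\log n$ bits, by encoding the dictionary instead of the outputs.

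Suppose the second interval reads much less. Then many different inputs to the first interval lead to exactly the same execution of the second. At every step of this common execution, we consider all the alternative values of the next $O(\log\log n)$ input bits. We call these alternatives *branches*. They are very short, but together they outnumber the bits written in the first interval.

If a branch reads much less than $\log n$ bits from the first interval, it has only a small polynomial number of possible executions. We take a much larger polynomial number of inputs to the first interval. We then write down the memory changes made by each input and the possible executions of each branch. This description yields an answer for a constant fraction of all pairs of an input and a branch. It thereby identifies more patterns absent from a random dictionary than its length allows.

Several ingredients come from earlier work.

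- Comparing few decision trees with a large random table is the classical counting argument for static bit-probe complexity [14].
- Naming a read by its position in the probe sequence is from [4], and unequal intervals are from [5].
- Checking a proposed execution against the true memory, and sharing the cost of that memory among many queries, follows Ko [9].
- For Theorem 2(2) we add cell sampling [12, 15], with acceptance probabilities equalised as in [11].

The new step is to apply counting to short branches taken all along one common execution. This makes the charge per time scale independent of the length of an operation.

### 1.4 Organisation

Section 2 sets up the notation. Section 3 derives Theorems 1 and 2 from four lemmas, which are proved in Sections 4 to 6. Section 7 proves Theorems 3 and 4.

## 2 Basic setup for the lower bounds

### 2.1 Basic notation

Logarithms are in base two and $n$ is sufficiently large. Let
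$$\mu=2\lfloor(\log n)/40\rfloor,\qquad m=2^\mu,\qquad Q=w\log n,\qquad T=\lceil\log^3 n\rceil .$$
We work over the alphabet $\Sigma=\{0,\dots,2^\delta-1\}$, where
$$100\log Q\le\delta\le\mu .$$
Binary streams will be handled by grouping bits into symbols.

Let $h$ be the power of two with $4\mu\le h\delta<8\mu$, and put $q=h\delta$. A *word* is a string in $\Sigma^h$, so it has $q$ bits. A *scale* is a power of two $K$ with $\sqrt m<K\le m$. There are $J=\mu/2$ scales.

We treat two cases together. In both, $k=K/\beta$, and $G_K(c)$ is a set of *lags* associated with a scale $K$ and a symbol $c$.

| | Counting case | Sampling case |
|---|---|---|
| $\beta$ | $h$ | least power of two that is $\ge Q^2$ |
| $G_K(c)$ | $\{K+k\,(c\bmod\beta)\}$ | $\{K,\dots,2K-1\}$ |
| $r$ | $q/(200(w+\log T))$ | $\delta/(14\log Q)$ |
| $\rho$ | $1$ | $2^{-\delta/2}$ |

The sampling case is needed only for Theorems 2(2) and 4. In both cases,
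$$4\le\beta\le2Q^2,\qquad \beta\mid 2^\delta,\qquad 4\le h\le k\le K/4,\qquad r\le\log n,\qquad\rho\ge m^{-1/2}.$$
The number $r$ need not be an integer.

A *candidate of scale $K$* is a pattern $\langle y,g,x\rangle=y\,?^{g-h}\,x$, where $x$ and $y$ are words, $x$ ends in $c$, and $g\in G_K(c)$. Since $K\le g<2K$, each candidate has a unique scale. Its *weight* is
$$\pi(\langle y,g,x\rangle)=\frac1{4J\,|G_K(c)|}.$$
The weight of a set of candidates is the sum of their weights.

There are at most $2m\cdot2^{2q}\le2m^{17}$ candidates, each shorter than $3m$. Their total length is at most $n$, even after every symbol or wildcard is expanded into $\delta$ bits or wildcards.

### 2.2 Information transfer and branches

Fix an algorithm and a length $M\ge8m$. Choose independently:

- a uniform stream $S\in\Sigma^M$;
- the algorithm's random string;
- a uniform scale $K$;
- a uniform $s\in\{3m+1,\dots,M-m\}$.

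Each value of $s$ has probability at most $2/M$. The *first interval* consists of arrivals $s-2K+1,\dots,s$. The *second interval* consists of arrivals $s+1,\dots,s+2k$. Let $Y\in\Sigma^{2K}$ be the input in the first interval. If $u-h+1,\dots,u$ all lie in that interval, we call $u$ a *position* and write $Y(u)$ for the word ending there.

A read after arrival $s$ is a *transfer read* if the latest write to that cell took place in the first interval. The *trace* of a sequence of probes lists the indices of its transfer reads and the values they return. The number of traces with at most $P$ probes and at most $R$ transfer reads is at most
$$\sum_{j\le R}\binom Pj2^{wj}\le(T2^w)^R\sum_j\binom PjT^{-j}\le(T2^w)^Re^{P/T}.\tag{1}$$

A *branch* is a pair $(i,c)$ with $s+k<i\le s+2k$ and $c\in\Sigma$. To execute it, run the algorithm on $S[1,i-1]$ and then give it $c$. The probes and output of the branch are those of this last arrival. There are $k2^\delta$ branches.

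The last word of the stream in branch $(i,c)$ is $x_{i,c}=S[i-h+1,i-1]\,c$. It does not depend on $Y$, because $k\ge h$. For every $g\in G_K(c)$, the number $i-g$ is a position.

**Definition 1.** The input $Y$ is *cheap* if the first interval has at most $KT$ probes, and the second has at most $kT$ probes and at most $kr$ transfer reads. A branch is *light* if it makes at most $T$ probes, makes at most $r$ transfer reads, and outputs 0.

In the counting case, a branch is *useful for $Y$* if $Y$ is cheap and the branch is light.

In the sampling case we make further independent choices. Put each memory cell into a set $U$ with probability $p=Q^{-7}$, and choose a uniform $\xi_{i,c}\in[0,1]$ for each branch. Let $A$ be the set of cells at which branch $(i,c)$ makes transfer reads. The branch is *useful for $Y$* if $Y$ is cheap, the branch is light, $A\subseteq U$, and $\xi_{i,c}\le p^{r-|A|}$.

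Since $p^r=\rho$ in the sampling case, the following holds in both cases.

> (∗) Fix $S,K,s$ and the algorithm's random string. If $Y$ is cheap, each light branch is useful with probability exactly $\rho$.

### 2.3 Many inputs with one execution

Let $\omega$ denote all the random choices above except $Y$. Given $\omega$, we assign each $Y$ a *label*. If $Y$ is not cheap, the label is $\bot$. Otherwise it consists of:

1. the register after arrival $s$;
2. the trace of the second interval;
3. in the sampling case, the *sample*: the cells of $U$ at which some light branch makes a transfer read, together with their contents after arrival $s$.

The first two items and $\omega$ determine the whole execution of the second interval, including the register and all writes. Indeed, a transfer read is answered by the trace. Any other read returns either a value written in the second interval or the value from before the first interval, which $\omega$ determines.

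A *class* is the set of all $Y$ with a given label. Put $N=2^{q/2}$. Let $Y_1=Y$, and draw $Y_2,\dots,Y_N$ independently and uniformly from the class of $Y$. Each pair $(\omega,Y_a)$ has the same distribution as $(\omega,Y)$. Given $\omega$ and the label, $Y_1,\dots,Y_N$ are independent and uniform in their class.

Finally, define
$$\mathcal E=\{\langle Y_a(i-g),\,g,\,x_{i,c}\rangle:\ (i,c)\text{ is useful for }Y_a,\ g\in G_K(c)\},\qquad\Gamma=Nk2^\delta\rho .$$
Each candidate in $\mathcal E$ matches a stream on which the algorithm reported no match. For an algorithm that never errs, $\mathcal E$ is therefore disjoint from the dictionary.

## 3 Overall proofs of the lower bounds

A *decoder* is a map $d\mapsto E(d)$ from binary strings to sets of candidates. The first lemma gives a dictionary that meets every heavy set with a short description.

**Lemma 1.** *For every decoder there is a set $\mathcal D$ of candidates with $|\mathcal D|\le2^{2q-1}$ such that, for all $d$,*
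$$|E(d)\cap\mathcal D|\ge\tfrac12\pi(E(d))-2|d|-5 .$$

**Definition 2.** Let $\mathcal D$ be a set of at most $2^{2q-1}$ candidates. An algorithm for $\mathcal D$ is *fast* if it satisfies two conditions. On every stream, each output after arrival $3m$ is wrong with probability at most $1/100$. On a uniform stream of length $M$, it makes $tM$ probes in expectation, where
$$t\le\frac{rJ}{384\log\beta}.$$

The next three lemmas show that a fast algorithm produces a set $\mathcal E$ which almost avoids the dictionary, is heavy, and has a short description.

**Lemma 2.** *For a fast algorithm, a uniformly chosen branch is useful for $Y$ with probability at least $0.42\rho$. Moreover,*
$$\mathbb E\big[\,|\mathcal E\cap\mathcal D|/\Gamma\,\big]\le\frac1{200J}.$$

**Lemma 3.** *For a fast algorithm,* $\ \mathbb E[\pi(\mathcal E)/\Gamma]\ge 1/(12J)$.

**Lemma 4.** *There is a decoder, independent of the algorithm and the dictionary, such that in every outcome $\mathcal E=E(d)$ for some $d$ with $|d|=o(\Gamma/J)$. This bound is uniform over algorithms and outcomes.*

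### 3.1 Obtaining the cell-probe lower bounds

**Proposition 1.** *In either case there is a set $\mathcal D$ of candidates with the following property. Any algorithm for $\mathcal D$ whose outputs after arrival $3m$ are each correct with probability at least $2/3$ makes*
$$\Omega\left(M\cdot\frac{r\log n}{\log\beta}\right)$$
*probes in expectation on a uniform stream of any length $M\ge8m$.*

*Proof.* Apply Lemma 1 to the decoder of Lemma 4. A majority vote over a constant number of independent copies reduces the error to $1/100$. It therefore suffices to show that no algorithm for $\mathcal D$ is fast.

Apply the inequality of Lemma 1 to the description of $\mathcal E$, divide by $\Gamma$, and take expectations. For a fast algorithm, Lemmas 2, 3 and 4 give
$$\frac1{200J}\ge\frac1{24J}-o\!\left(\frac1J\right),$$
which is false. ∎

*Proof of Theorem 2.* Take $\delta=\mu$, so that $h=4$. In the counting case the dictionary is sparse, $\beta=4$, and $r=\Omega(\log n/(w+\log\log n))$. This gives part 1. In the sampling case $r=\Omega(\log n/\log\log n)$ and $\log\beta=O(\log\log n)$. This gives part 2. ∎

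*Proof of Theorem 1.* Use the counting case with $\delta=\lceil100\log Q\rceil=O(\log\log n)$. Expand every symbol of the dictionary into $\delta$ bits, and every wildcard into $\delta$ wildcards. The result is a sparse binary dictionary.

An algorithm for it solves the original instance if we feed it $\delta$ bits per symbol and keep the last output. Since $\log\beta\le\log\log n$, Proposition 1 gives
$$\Omega\left(\frac{\log^2n}{(w+\log\log n)\log\log n}\right)$$
probes per $\delta$ bits. Dividing by $\delta$ proves the theorem. ∎

## 4 A hard dictionary

*Proof of Lemma 1.* Include each candidate in $\mathcal D$ independently, with probability equal to its weight. The candidates of each scale have total weight $2^{2q}/(4J)$, so $\mathbb E|\mathcal D|=2^{2q}/4$. The size condition thus holds with probability at least $1/2$.

For a fixed set $E$ of candidates,
$$\mathbb E\big[2^{-|E\cap\mathcal D|}\big]=\prod_{P\in E}\Big(1-\frac{\pi(P)}2\Big)\le2^{-\pi(E)/2}.$$
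By Markov's inequality, the condition for a given string $d$ fails with probability at most $2^{-2|d|-5}$. These probabilities sum to $1/16$ over all binary strings. Hence some $\mathcal D$ satisfies all the conditions. ∎

## 5 The information transfer of a fast algorithm

### 5.1 Many branches are useful

*Proof of Lemma 2.* Let $R$ be the number of transfer reads in the second interval. We first bound $\mathbb E[R/k]$.

Fix the stream and the random string. Consider a read at arrival $i$ of a cell last written at arrival $i-v$, where $v\ge1$. It is counted in $R$ only if
$$s-2K<i-v\le s<i\le s+2k .$$
For a given $K$, at most $\min(v,2k)$ values of $s$ satisfy this, and none does unless $v<3\beta k$.

We sum $\min(v,2k)/k$ over the scales with $v<3\beta k$. The values of $k$ are distinct powers of two. Those with $k\ge v$ contribute at most 2 in total. There are at most $\log\beta+3$ others, each contributing at most 2. The sum is therefore at most $2\log\beta+8\le6\log\beta$. Adding over all reads,
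$$\mathbb E[R/k]\le tM\cdot\frac1J\cdot\frac2M\cdot6\log\beta\le\frac r{32}.\tag{2}$$

For each $K$, the two intervals have at most $4Kt$ and $4kt$ probes in expectation. Since $t\le\log^2n=o(T)$, Markov's inequality and (2) show that $Y$ fails to be cheap with probability at most $1/32+o(1)$.

For uniform $c$, the stream $S[1,i-1]\,c$ has the same distribution as $S[1,i]$. A uniform branch therefore makes at most $2t$ probes in expectation. By (2), it makes at most $r/32$ transfer reads in expectation. It exceeds one of the two limits in Definition 1 with probability at most $1/32+o(1)$.

Each candidate matches the stream of this branch with probability $2^{-2q}$. So the correct output is 1 with probability at most $1/2$, and the algorithm outputs 1 with probability at most $0.51$. Altogether, $Y$ is cheap and the branch is light with probability at least
$$1-0.51-\tfrac1{16}-o(1)\ge0.42 .$$
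The first claim follows from (∗).

For the second claim, let $\mathcal D_K$ be the set of dictionary patterns of scale $K$. Let $X$ be the number of them that match the stream of a uniform branch. Every member of $\mathcal E\cap\mathcal D$ is such a match for a branch that is useful for some $Y_a$. Each $(\omega,Y_a)$ is distributed as $(\omega,Y)$, so (∗) gives
$$\mathbb E\big[|\mathcal E\cap\mathcal D|/\Gamma\big]\le\mathbb E\big[X\cdot\mathbf 1[\text{the branch outputs }0]\big].$$
On every fixed stream with $X>0$, the output is 0 with probability at most $1/100$. Finally,
$$\mathbb E X=\frac1J\sum_K|\mathcal D_K|\,2^{-2q}\le\frac1{2J}.\qquad∎$$

### 5.2 Useful branches give many distinct candidates

*Proof of Lemma 3.* We show that the class of a cheap $Y$ is almost always large. We deduce that the inputs $Y_a$ mostly have different words, and then bound the weight of $\mathcal E$.

**Classes are large.** Fix $\omega$. The register has $2^{o(K)}$ values. By (1), the number of traces of cheap inputs is at most
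$$2^{kr(w+\log T)+2k}.$$
In the counting case $kq=K\delta$, so the exponent is $K\delta/200+o(K\delta)$. In the sampling case it is $o(K\delta)$, because $r\le\delta$, $w+\log T\le Q$ and $k\le K/Q^2$.

In the sampling case we must also count samples. Call a sample *small* if it has at most $2pKT$ cells. Fix the first two items of the label. This fixes the register at the start of every branch.

The first $T$ probes of a branch then follow a fixed decision tree with at most $2^{wT}$ nodes. There are at most $n$ branches. So each entry of the sample, a cell with its contents, lies in a fixed set of at most $n2^{wT+w}<2^{3wT}$ possibilities. Since $wT^2=O(Q^6)$, the number of small samples is at most
$$2^{6pwT^2K}=2^{o(K)}.$$

In both cases, then, there are at most $2^{K\delta/100}$ labels of cheap inputs, leaving aside labels whose sample is not small.

Now let $\omega$ be random again. A cheap $Y$ writes at most $KT$ cells in the first interval, and these are independent of $U$. By the Chernoff bound, $Y$ is cheap and has a sample that is not small with probability at most $e^{-pKT/3}$.

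Call a class *large* if it contains at least a $2^{-K\delta/50}$ fraction of $\Sigma^{2K}$. The probability that $Y$ is cheap and its class is not large is at most
$$2^{-K\delta/100}+e^{-pKT/3}=n^{-\omega(1)},\tag{3}$$
where the second term occurs only in the sampling case, and $n^{-\omega(1)}$ denotes a superpolynomially small quantity.

**Most words are new.** Call a position $u$ *stale for $Y_a$* if $Y_a(u)=Y_b(u)$ for some $b<a$. Fix $Y_1,\dots,Y_{a-1}$. At each position, at most $N=2^{q/2}$ words would be stale.

First consider a uniform string from $\Sigma^{2K}$ in place of $Y_a$. If it has more than $K/16$ stale positions, then some residue class modulo $h$ contains more than $K/(16h)$ of them. A residue class has at most $2K/h$ positions, and their words are disjoint. The probability is therefore at most
$$h\cdot2^{2K/h}\cdot2^{-(q/2)K/(16h)}\le2^{-K\delta/40}.$$
For a uniform member of a large class, the probability is at most
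$$2^{K\delta/50}\cdot 2^{-K\delta/40}=2^{-K\delta/200}.\tag{4}$$

**Different branches have different last words.** For $i<i'$, the strings $S[i-h+1,i-1]$ and $S[i'-h+1,i'-1]$ are equal with probability $2^{-(h-1)\delta}\le m^{-3}$. This is true even if they overlap, as can be seen by exposing the symbols from left to right. There are at most $m^2$ pairs $i,i'$. So all the words $x_{i,c}$ are distinct, except with probability at most $1/m$.

Call $a$ *good* if the words $x_{i,c}$ are distinct and $Y_a$ has at most $K/16$ stale positions. By (3) and (4),
$$\Pr[Y_a\text{ is cheap and }a\text{ is not good}]\le 2/m=o(\rho).\tag{5}$$

**The weight of $\mathcal E$.** Let $\mathcal G$ be the set of triples $(a,i,c)$ such that $a$ is good and $(i,c)$ is useful for $Y_a$. By Lemma 2 and (5),
$$\mathbb E[|\mathcal G|/\Gamma]\ge0.42-o(1).$$
For such a triple, let $\sigma(a,i,c)$ be the fraction of lags $g\in G_K(c)$ for which $i-g$ is stale for $Y_a$.

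The candidates obtained from triples in $\mathcal G$ and non-stale positions are all distinct. Their last word determines $(i,c)$, and their lag then determines the position. Different inputs have different non-stale words at that position. Hence
$$4J\,\pi(\mathcal E)\ge|\mathcal G|-\sum_{(a,i,c)\in\mathcal G}\sigma(a,i,c).$$

We claim that the last sum, divided by $\Gamma$, has expectation at most $1/16$.

- In the counting case, the position $i-K-k(c\bmod\beta)$ determines $i$ and $c\bmod\beta$. Each position is therefore used by at most $2^\delta/\beta$ branches. The sum is at most $N\cdot(K/16)\cdot2^\delta/\beta=\Gamma/16$.
- In the sampling case, each branch uses $K$ distinct positions. Each term is at most $1/16$, and $\mathbb E[|\mathcal G|/\Gamma]\le1$ by (∗).

Thus $4J\,\mathbb E[\pi(\mathcal E)/\Gamma]\ge0.42-1/16-o(1)\ge1/3$. ∎

## 6 An encoding of the excluded candidates

The decoder cannot simulate the algorithm, because the algorithm may contain the entire dictionary. Instead we give it a few explicit tests for each branch.

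*Proof of Lemma 4.* If the common label is $\bot$, then $\mathcal E$ is empty and we use the empty string. Otherwise all the inputs $Y_a$ are cheap.

Let $\Delta_a$ map each cell written in the first interval on input $Y_a$ to its contents after arrival $s$. It is undefined on all other cells. Let $W$ be the union of the domains of $\Delta_1,\dots,\Delta_N$, so $|W|\le NKT$. Rename these cells $1,\dots,|W|$. A name together with the contents of a cell now takes $O(Q)$ bits, however long the original address was.

**Certificates.** Suppose $(i,c)$ is useful for $Y_a$. Consider the reads made by this branch to cells that have not been written since arrival $s$. For each such cell $z\in W$, record the test "$\Delta(z)=\Delta_a(z)$", where "undefined" is allowed as a value. The resulting list of at most $T$ tests is a *certificate* for $(i,c)$.

We claim that if $\Delta_b$ passes these tests, then $(i,c)$ is useful for $Y_b$. The inputs $Y_a$ and $Y_b$ have the same label. So the branch starts with the same register on both, and the same writes have been made since arrival $s$. The memory before the first interval is also the same.

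By induction over the probes, the two executions access the same cells, read the same values, and agree on which reads are transfer reads. For a cell written since arrival $s$, or a cell outside $W$, this is immediate. For every other cell it follows from the corresponding test.

The branch is therefore light for $Y_b$ and has the same set $A$ of transfer cells. As $Y_b$ is cheap, the claim follows. Consequently, $(i,c)$ is useful for $Y_b$ *if and only if* $\Delta_b$ passes some certificate for $(i,c)$.

**There are few certificates.** Given $\omega$ and the label, the trace of a branch determines its execution, and hence its certificate. In the counting case, (1) bounds the number of certificates for a branch by
$$e(T2^w)^r=e\,2^{q/200}.$$

In the sampling case there is at most one. Suppose the branch is useful for both $Y_a$ and $Y_b$. Consider the first read at which the executions differ, either in the value or in whether it is a transfer read. Both read the same cell $z$, and at least one of the reads, say that for $Y_a$, is a transfer read.

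Then $z\in U$, so $z$ and its contents belong to the sample of $Y_a$. The input $Y_b$ has the same sample, so $\Delta_b(z)=\Delta_a(z)$. Neither execution has written $z$ since arrival $s$. Both reads are therefore transfer reads with the same value, a contradiction.

**The description.** Using self-delimiting lists, and numbering arrivals relative to $s$, we write down:

1. $K$ and the symbols of the second interval;
2. $Y_a$ and $\Delta_a$ for every $a$;
3. the distinct certificates of every branch.

The decoder runs the tests to find the useful branches of each $Y_a$, and forms $\mathcal E$ from its definition. It maps malformed strings to the empty set. It depends only on the parameters of Section 2.1.

The length of the description is
$$|d|=O\big(NKTQ+k2^\delta2^{q/200}TQ\big).$$
Since $TQJ=O(Q^5)$,
$$\frac{|d|\,J}{\Gamma}=O\left(\frac{\beta Q^5}{2^\delta\rho}+\frac{2^{q/200}Q^5}{N\rho}\right).$$
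The first term is $o(1)$, because $\beta\le2Q^2$ and $2^\delta\rho\ge Q^{50}$. For the second, $\delta\le q/4$ gives $N\rho\ge2^{3q/8}$ and $Q^5\le2^{q/80}$. So it is also $o(1)$. ∎

## 7 Lower bounds for edit distance and other problems

Each reduction below increases $n$ at most polynomially, which changes the bounds only by constant factors.

### 7.1 Closest substring, regular expressions and context-free languages

*Proof of Theorem 3.* Let $\mathcal D$ be the binary dictionary from the proof of Theorem 1, and put $\ell=3m\delta$. Every pattern is shorter than $\ell$, has exactly $2q$ non-wildcards, and ends in a non-wildcard. By Proposition 1, only outputs after the $\ell$-th bit need be correct.

**Closest substring.** For each $P\in\mathcal D$ and $b\in\{0,1\}$, form the *block* $b\,?^{\ell-1-|P|}P$. Replace its wildcards by a third symbol $\star$, which never occurs in the stream. Let $F$ be the concatenation of the blocks, separated by $\star^{2\ell}$. Then $|F|=O(n^2)$.

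Let $V$ be the latest $\ell$ bits of the stream. We claim that, under either distance, the output is at most $\ell-2q-1$ exactly when a pattern matches. If a pattern matches, one of its two blocks is at Hamming distance $\ell-2q-1$ from $V$.

Conversely, suppose a substring $B$ of $F$ has edit distance at most $\ell-2q-1$ from $V$. Then $|B|<2\ell$, so $B$ meets at most one block and contains at most $2q+1$ bits. The cost of an alignment is $\ell$, minus the number of equal aligned pairs, plus the number of symbols deleted from $B$.

An optimal alignment must therefore match all $2q+1$ bits of a block and delete nothing. The first and last symbols of the block are bits, so $B$ contains the whole block. With no deletions we have $|B|\le\ell$. Thus $B$ equals the block and there are no insertions, so its pattern matches. Since edit distance is at most Hamming distance, this proves the claim for both.

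**Regular expressions.** Take $(0|1)^*$ followed by the union of the patterns, with $(0|1)$ in place of each wildcard.

**A context-free language.** Use the following linear grammar with start symbol $A$, where $a$ ranges over $\{0,1,?,\#\}$:
$$A\to aA\mid\#B,\qquad B\to0B0\mid1B1\mid{?}B0\mid{?}B1\mid\#C,\qquad C\to aC\mid\varepsilon .$$
Give the recogniser $\#P_1^R\#P_2^R\#\cdots\#$, where $P_1^R,P_2^R,\dots$ are the reversed patterns of $\mathcal D$. Then give it $n$ uniform bits. After each of these bits, the input so far is in the language exactly when a pattern matches a suffix of the bit stream. The total length is $O(n)$, and the proof of Theorem 1 applies to the last $n$ arrivals. ∎

### 7.2 Weighted edit distance

*Proof of Theorem 4.* Let $\mathcal D$ be the dictionary from the proof of Theorem 2(2). Each of its patterns has $2h=8$ non-wildcards. We first express matching on a stream $S[1,n]$ as an alignment problem with non-negative *gains*, and then turn gains into costs.

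**One round.** A *lane* is a pair $(e,P)$ with $3m<e\le n$ and $P\in\mathcal D$. It represents an occurrence of $P$ ending at arrival $e$. Number the lanes $(e_j,P_j)$, for $j=1,\dots,L$, so that $e_1\ge\dots\ge e_L$.

Let $F_0$ be the concatenation of the strings $f_{j,1}\cdots f_{j,n}$ in order of $j$, where all these symbols are distinct. We present $S[i]$ as the new symbol $(i,S[i])$.

Let $\chi_j(i,c)=1$ if $P_j$, placed so that it ends at $e_j$, has the non-wildcard $c$ at arrival $i$. Otherwise let it be 0. Put $H=11nL$. For $i\le e_j$, aligning $f_{j,i}$ with $(i,c)$ has gain
$$H+\chi_j(i,c)+9j\cdot\mathbf 1[i=1]+9(L+1-j)\cdot\mathbf 1[i=e_j].$$
All other pairs have gain 0. Every positive gain lies between $H$ and $H+10L$.

Consider an order-preserving alignment of maximum gain after arrival $e>3m$. Staying in one lane $j$ with $e_j=e$ gains at least $eH$. An alignment with fewer than $e$ positive pairs gains at most $(e-1)H+10nL<eH$.

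So each arrival $i\le e$ is aligned with some $f_{j_i,i}$ at positive gain, and $j_1\le\dots\le j_e$. All these lanes have $e_{j_i}\ge e_{j_e}\ge e$, so the last term of the gain can occur only at $i=e$. Each lane contributes at most 8 through $\chi$. The total gain is therefore at most
$$eH+9j_1+9(L+1-j_e)+8(j_e-j_1+1)=eH+9(L+1)+8-(j_e-j_1).$$
It reaches $eH+9(L+1)+8$ exactly when the alignment stays in one lane $j$, with $e_j=e$ and all eight non-wildcards matched. Thus the maximum gain determines whether a pattern matches at arrival $e$.

**Many rounds.** To make the stream as long as the fixed string, up to a constant factor, we repeat this $n^2$ times. Using new symbols, let
$$F=a_1\star^n a_2\star^n\cdots a_{n^2}\star^nF_0 .$$
Precede round $v$ by a new stream symbol $a'_v$. Aligning $a_v$ with $a'_v$ gains $C=2H|F_0|+1$, and all other new pairs gain 0.

The value $C$ exceeds the total gain available in $F_0$. During round $v$, an optimal alignment therefore pairs $a_1,\dots,a_v$ with $a'_1,\dots,a'_v$. It follows that only the current round can gain in $F_0$. The maximum gain is $vC$ plus the single-round maximum. It can be attained with every stream symbol aligned, by aligning the earlier rounds with the runs of $\star$.

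**Costs.** Let each insertion and deletion cost $2C$. Let a substitution between two distinct symbols, in either direction, cost $2C$ minus their gain. All costs lie in $[C,2C]$. They satisfy the triangle inequality, so the edit distance is attained by an alignment.

No stream symbol occurs in $F$. An alignment of $F$ with a suffix of the stream therefore costs
$$2C|F|+2C\cdot(\text{number of insertions})-(\text{total gain}).$$
The maximum gain is attained without insertions. The output of Problem 3 is thus $2C|F|$ minus the maximum gain, which determines the dictionary output.

Use an independent uniform stream in each round. Proposition 1 applies to every round, since the earlier rounds can be treated as part of the algorithm's random string and initial state. Each round costs $\Omega(n(\log n/\log\log n)^2)$ probes in expectation. Both $F$ and the whole stream have length $\Theta(n^3)$, and the alphabet size and $C$ are polynomial in $n$. ∎
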